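\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Emb}{Emb}

\title[Universal dynamics of full dimension]{Universal dynamics of full dimension in the family of planar and spatial $N$-body problems}
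\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Garrido and Mart\'in proved that renormalized Poincar\'e maps of restricted problems of celestial mechanics approximate every symplectic embedding of the two-dimensional disk. Their number of bodies depends on the embedding and on the precision. We show that, for the unrestricted problem, the number of bodies can be fixed and the dimension can be maximal. For every $N\ge4$, primitive renormalizations of Poincar\'e maps of the Newtonian $N$-body problem, with suitable positive masses, approximate every symplectic embedding of the ball of dimension $4N-8$ in the planar case and $6N-12$ in the spatial case. These are the dimensions of the reduced Poincar\'e sections. The approximation holds in the smooth and in the analytic topologies. The proof uses weak close encounters between $N-2$ small bodies near the Lagrange point $L_4$. Arbitrarily many impact parameters are prescribed by means of finitely many initial phases.
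\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Arnold \cite{Ar} took the orbits of celestial mechanics as the standard of complexity against which to measure steady fluid flows. Berger, Florio and Peralta-Salas \cite{BFP} later found steady Euler flows whose return maps approximate all area preserving dynamics of the disk. This turned the comparison around: it became natural to ask whether gravitation can do the same.

Garrido and Mart\'in \cite{GM} gave an answer for a family of models. They approximate any symplectic embedding of the disk by a renormalized Poincar\'e map of a restricted planar circular problem. Their proof needs homoclinic tangencies of arbitrarily high order, and each additional order is paid for with additional primaries. In this paper we fix the number of bodies, give all of them positive mass, and approximate arbitrary symplectic dynamics in all the degrees of freedom at once.

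\subsection{Universal dynamics}

Let $\B$ be the closed unit ball of a symplectic vector space. For $r\in\{2,\dots,\infty,\omega\}$, let $\Emb^r(\B)$ be the set of symplectic $C^r$ embeddings of $\B$ into that space. Convergence in $C^\omega$ means uniform convergence on some complex neighborhood of $\B$. We use the same notion of renormalization as \cite{GM}.

\begin{defn}
A map $F\in\Emb^r(\B)$ is a \emph{primitive renormalization} of a symplectic map $\cP$ if $\cP^T\circ\phi=\phi\circ F$ on $\B$ for some $T\ge1$ and some conformally symplectic chart $\phi$ defined on $\B\cup F(\B)$, and the sets $\cP^p(\phi(\B))$, $0\le p<T$, are pairwise disjoint. A map, or a family of maps, is \emph{$C^r$-universal} if its primitive renormalizations are dense in $\Emb^r(\B)$.
\end{defn}

Universal maps were introduced by Bonatti and D\'iaz \cite{BD} and by Turaev \cite{Tu}. Among area preserving maps they are generic in Newhouse domains \cite{GST} and in the presence of an elliptic point \cite{GT}. For higher dimensions see \cite{BT2} in the symplectic case and \cite{MT} in the dissipative case. These results rely on perturbations in an infinite-dimensional space of systems, which Newton's equations do not allow. Newhouse domains for restricted problems are constructed in \cite{GMP}, and \cite{GM} builds on that work.

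\begin{thm}\label{thm:intro}
Fix $N\ge4$, $d\in\{2,3\}$ and $r\in\{2,\dots,\infty,\omega\}$. The Poincar\'e maps of the $N$-body problem in $\R^d$ with positive masses, reduced by translations and rotations at fixed energy and angular momentum, form a $C^r$-universal family in dimension $2d(N-2)$.
\end{thm}

The precise statement is Theorem~\ref{thm:main}. The dimension cannot be increased, since it is that of the whole reduced section. For example, four bodies approximate all symplectic embeddings of the $8$-ball in the plane, and of the $12$-ball in space.

As in \cite{GM}, the universal object is a family: the masses depend on the target and on the precision. Any finite list of targets is approximated by one system, and by an open set of them. We do not obtain a single system that is universal, and the method does not cover $N=3$.

\subsection{Weak encounters near $L_4$}

Two primaries move close to an ellipse, and $n=N-2$ bodies with masses of order $\eps$ oscillate with small amplitude $R$ around their Lagrange point. The reduction removes exactly as many dimensions as the relative motion of the primaries has. The section is therefore the phase space of the small bodies.

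We follow a box of size $b\ll R$ for a time of order $R^{-2}$. If two small bodies pass at a distance of order $b$, their velocities change by an amount of order $\eps/(Rb)$. We take $\eps=Rb^2$. The encounter then acts on the rescaled box as a nonlinear map of bounded distortion, which we call a kick. Its formula is the classical impulse approximation. The deflection angles tend to zero, unlike those of the strongly hyperbolic orbits of the second species in \cite{BM}.

\subsection{Tuning the encounters}

We need an unbounded number of kicks with prescribed impact parameters. Each impact parameter is governed by the fractional part of a large multiple of an analytic function of the $2n$ initial phases. We choose the amplitudes so that collisions are only just possible. These functions are then the entry and exit times of a line through translates of a convex body, and the location of their singularities shows that they are linearly independent. Hence their fractional parts are jointly equidistributed. Equidistribution of fast phases was used to locate stable periodic orbits by Neishtadt, Sim\'o, Treschev and Vasiliev \cite{NSTV}.

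\subsection{From kicks to arbitrary maps}

The last step is a Lie algebra argument in the spirit of Anders\'en and Lempert \cite{AL} and Berger and Turaev \cite{BT1}. Kicks cannot be inverted, since gravity is attractive, and they must be applied in chronological order. We deal with both restrictions by the saturation method of geometric control theory \cite{Ju}.

\subsection{Organization of the article}

Section~\ref{sec:main} states the intermediate results and deduces the main theorem. Section~\ref{sec:L4} studies the Lagrange point and the collision set. Section~\ref{sec:tune} selects the initial phases, and Section~\ref{sec:ren} proves the convergence of the renormalized maps. Section~\ref{sec:gen} shows that kicks generate all symplectic maps. Appendix~\ref{app} contains the polynomial approximation that we need.

\section{Main results}\label{sec:main}

\subsection{The $N$-body problem with two primaries}

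Let $n=N-2\ge2$ and fix $m_1,\dots,m_n>0$. The masses are $1-\mu$, $\mu$ and $\eps m_1,\dots,\eps m_n$. Let $Q$ be the relative position of the primaries, and let $q_j$ be the position of the $j$th small body with respect to their barycenter. Denote the conjugate momenta by $P$ and $\eps m_jp_j$. At zero total momentum the Hamiltonian is
\[
H=\frac{|P|^2}{2\mu(1-\mu)}-\frac{\mu(1-\mu)}{|Q|}+\eps\sum_jm_jH_0(q_j,p_j;Q)+\frac{\eps^2}2\Big|\sum_jm_jp_j\Big|^2-\eps^2U,
\]
where
\[
H_0=\frac{|p|^2}2-\frac{1-\mu}{|q+\mu Q|}-\frac{\mu}{|q-(1-\mu)Q|},\qquad U=\sum_{j<j'}\frac{m_jm_{j'}}{|q_j-q_{j'}|}.
\]
Given $e\in(0,1)$, we fix the energy and the angular momentum $C$ by
\[
H=-\tfrac12\mu(1-\mu),\qquad |C|=\mu(1-\mu)\sqrt{1-e^2},
\]
with $C>0$ if $d=2$, and take the quotient by rotations.

Let $t$ be the mean anomaly of the osculating ellipse of $(Q,P)$. From now on $z=(q_j,p_j)_j$ is written in the orthonormal frame attached to that ellipse. For $\eps=0$ the ellipse has semimajor axis $1$ and eccentricity $e$, and $H_0$ becomes the $2\pi$-periodic Hamiltonian of the elliptic restricted three-body problem. Put $\Omega=\sum_j m_j\,dp_j\wedge dq_j$, and write $X_F$ for the Hamiltonian vector field of $F$ with respect to $\Omega$.

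\begin{lem}\label{lem:red}
Let $(\mu,e)$ range in a compact subset of $(0,1)^2$. Consider bounded $z$ with the small bodies away from the primaries and $|\eps U|\le1$. For small $\eps$, $(t,z)$ are coordinates on the reduced level set, and
\begin{equation}\label{eq:red}
\frac{dz}{dt}=X_{\sum m_jH_0}(z,t)-\eps\big(1+O(\eps)\big)X_U(z)+O(\eps).
\end{equation}
This also holds for nearby complex $z$ to which the mutual distances extend. The reduced symplectic form on $\{t=0\}$ is $\eps(\Omega+O(\eps))$, and it extends analytically across the collisions of the small bodies.
\end{lem}

\begin{proof}
The two constraints are $O(\eps)$ perturbations of the Keplerian ones, analytic in $(t,z,\eps U)$. By the implicit function theorem they determine the osculating semimajor axis $1+O(\eps)$ and eccentricity $e+O(\eps)$. The equations for $(Q,P)$ are an $O(\eps)$ perturbation of Kepler's and do not contain $U$. So $\dot t=1+O(\eps)$ and the frame has angular velocity $O(\eps)$. This gives \eqref{eq:red}.

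Let $g\in SO(d)$ be the frame and $\Lambda$ the Delaunay action conjugate to $t$. Up to an exact form, the Liouville form is
\[
\Lambda\,dt+\eps\sum_jm_j\,p_j\,dq_j+\langle g^{-1}C,g^{-1}dg\rangle .
\]
Fix $C$. If $d=2$, the last term is closed. If $d=3$, its differential is a constant multiple of the area form of the sphere on which $g^{-1}C$ lies. The two horizontal components of $g^{-1}C$ are those of $\eps\sum m_jq_j\times p_j$, so this differential is $O(\eps^2)$.
\end{proof}

We denote by $\cP$ the Poincar\'e map from $t=0$ to $t=2\pi$, that is, from one pericenter of the primaries to the next.

\subsection{Normal form at the Lagrange point}

We regard $\C^d$ as a real symplectic space, with Hamilton's equations $\dot\zeta=2i\,\partial_{\bar\zeta}\cH$. Complex points and complex neighborhoods refer to its complexification. The coordinates $\zeta_1,\zeta_2$ are planar, and $I_\alpha=|\zeta_\alpha|^2/2$ for $\alpha=1,2$. The coordinate $\zeta_3$ is vertical. All vertical objects are to be omitted when $d=2$. Products, quotients, exponentials and arguments of vectors of $\C^2$ are taken componentwise, and phase factors act only on the planar coordinates.

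Let $\mu_R=\frac12(1-\sqrt{23/27})$ be Routh's mass ratio.

\begin{prop}\label{prop:L4}
Let $\mu_0\in(0,\mu_R)$. Arbitrarily close to $(\mu_0,0)$ there is $(\mu_*,e_*)$, with $e_*>0$, having the following properties. For $(\mu,e)$ near $(\mu_*,e_*)$ there is a $2\pi$-periodic symplectic change $(q,p)=\Psi_t(\zeta)$ centered at $L_4$. It is analytic in all variables and parameters, conjugates the vertical reflection to $\zeta_3\mapsto-\zeta_3$, and transforms $H_0$ into $\cH+O(|\zeta|^7)$, where
\[
\cH=\omega(\mu,e)\cdot I+\tfrac12\langle AI,I\rangle+I_1S_1(\zeta_3)+I_2S_2(\zeta_3)+\cH_4(\zeta_3)+\cH_6(I,\zeta_3).
\]
Here $S_1,S_2$ are quadratic forms and $\cH_k$ has degree $k$ in $\zeta$. Moreover, at $(\mu_*,e_*)$:
\begin{enumerate}
\item[(a)] The map $(\mu,e)\mapsto\omega$ is a local diffeomorphism, and its value $\omega^*$ has finite odd order $\ell$ in $\R^2/\Z^2$.
\item[(b)] The matrix $A$ and the form $S_1$ are nondegenerate.
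\item[(c)] Let $\Pi_t$ be the position component of $D\Psi_t(0)$. The kernel of $\Pi_t$ on $\C^2$ is $\{(u,B_tu):u\in\C\}$, with $B_t$ real linear and $\det B_t=-1$. The function $(t,\theta)\mapsto|B_te^{i\theta}|$ attains its minimum $s_*<1$ at exactly two points, $(t_*,\theta_*)$ and $(t_*,\theta_*+\pi)$ modulo $2\pi$, and both are nondegenerate.
\end{enumerate}
\end{prop}

We fix such a point $(\mu_*,e_*)$. Unless stated otherwise, $A$, $S_\alpha$, $\Pi_t$ and $B_t$ are evaluated there.

\subsection{Collisions of the linear motions}

Given amplitudes $a_j\in(0,\infty)^2$ and phases $x_j\in\R^2$, consider the planar linear motions $\zeta_j=e^{i(\omega^*t+x_j)}a_j$. Bodies $j$ and $j'$ \emph{collide} at time $t$ if $\Pi_t(\zeta_j-\zeta_{j'})=0$. Let $\Gamma\subset\R^4$ be the lattice generated by $2\pi\Z^4$, $2\pi(\omega^*,\omega^*)$ and $(\pi,\pi,\pi,\pi)$.

\begin{prop}\label{prop:coll}
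The amplitudes can be chosen so that the following holds for $1\le j<n$.
\begin{enumerate}
\item[(a)] The vector $\kappa_j=\frac12A(a_{j+1}^2-a_j^2)$ is a primitive vector of $\Z^2$ with nonzero components. Also $a_{j,\alpha}\ne a_{j+1,\alpha}$ for $\alpha=1,2$, and $\sum_\alpha(a_{j+1,\alpha}^2-a_{j,\alpha}^2)S_\alpha$ is nondegenerate.
\item[(b)] Only consecutive bodies can collide. There is a convex body $K_j\subset\R^4$, with analytic boundary of positive curvature, such that the collisions of $j$ and $j+1$ with $t\in\R/2\pi\ell\Z$ correspond bijectively to the $\gamma\in\Gamma$ for which $(x_j,x_{j+1})\in\partial K_j+\gamma$. The collision time $t_j(x)$ for $\gamma=0$ is analytic in $x\in\partial K_j$.
\item[(c)] The plane $x_{j+1}-x_j=(0,\pi)$ meets the interior of $K_j$.
\end{enumerate}
\end{prop}

We fix the amplitudes constructed in the proof of this proposition.

\subsection{Renormalization of the Poincar\'e map}

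Let $E=(\C^d)^n$, where the symplectic form of the $j$th factor has weight $m_j$. It is isomorphic to the standard $\R^{2dn}$. Define the linear Hamiltonian vector field $\cN$ on $E$ by
\begin{equation}\label{eq:N}
(\cN Z)_{j,\alpha}=i\,a_{j,\alpha}\sum_{\beta=1}^2A_{\alpha\beta}a_{j,\beta}\re Z_{j,\beta},\qquad
(\cN Z)_{j,3}=i\sum_{\beta=1}^2a_{j,\beta}^2\,\partial_{\bar\zeta_3}S_\beta(Z_{j,3}).
\end{equation}
It will describe the slow deformation of the box between encounters.

An \emph{encounter} is a triple $\sigma=(j,\tau,x)$ with $\tau\in(0,2\pi)$ and $x\in\partial K_j$. Put $t=t_j(x)$, let $v_\sigma\neq0$ be the relative velocity of the two linear motions at their collision, and set
\[
\Pi_\sigma Z=\Pi_t\big(e^{i(\omega^*t+x_j)}Z_j-e^{i(\omega^*t+x_{j+1})}Z_{j+1}\big).
\]
Let $k_\sigma(Z)$ be the component of $\Pi_\sigma e^{\tau\cN}Z$ along the positive unit normal to $v_\sigma$ in the plane, and let $h_\sigma(Z)$ be its vertical component. These linear forms Poisson commute. For $c\in\R\setminus\{0\}$, the \emph{kick} $\Phi_{\sigma,c}$ is the time-one map of
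\begin{equation}\label{eq:kick}
\frac{m_jm_{j+1}}{|v_\sigma|}\log\big((c+k_\sigma)^2+h_\sigma^2\big).
\end{equation}
We restrict it to the complex ball $|Z|<c_0|c|$. The constant $c_0>0$ is independent of $\sigma$ and so small that $|\Pi_\sigma e^{\tau\cN}Z|<|c|/4$ on this ball.

Put $\psi_j(\tau)=(0,\pi)+(\tau-\pi)\kappa_j$. Fix a small open interval $\cI\ni\pi$ such that the plane $x_{j+1}-x_j=\psi_j(\tau)$ meets the interior of $K_j$ for all $j$ and all $\tau\in\cI$. An encounter is \emph{admissible} if $\tau\in\cI$ and $x$ lies in this plane. A \emph{word} is a composition
\[
\cW=\Phi_{\sigma_M,c_M}\circ\dots\circ\Phi_{\sigma_1,c_1},
\]
on its natural domain, where the encounters are admissible and their times satisfy $\tau_1<\dots<\tau_M$.

\begin{thm}\label{thm:ren}
Let $\cW$ be a word, $\cK$ a compact subset of its complex domain, and $\eta>0$. For every small $\eps>0$ there are parameters $(\mu,e)$, an integer $T$ and an analytic conformally symplectic chart $\phi$ such that
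\[
\sup_{\cK}\big|\phi^{-1}\circ\cP^T\circ\phi-e^{2\pi\cN}\circ\cW\big|<\eta,
\]
and the sets $\cP^p(\phi(\cK))$, $0\le p<T$, are pairwise disjoint. As $\eps\to0$, the parameters tend to $(\mu_*,e_*)$ and the domains of the charts exhaust the space.
\end{thm}

Call a map \emph{elementary} if it is a finite composition of time-one maps of real polynomial Hamiltonians.

\begin{thm}\label{thm:gen}
Let $F_1,\dots,F_s$ be elementary maps of $E$ defined on a compact complex neighborhood $\cK$ of $\B$. There are $Y_1,\dots,Y_s\in E$ such that, for every $\eta>0$, some word $\cW$ satisfies
\[
\big|e^{2\pi\cN}\cW(Y_l+Z)-Y_l-F_l(Z)\big|<\eta\qquad(Z\in\cK,\ 1\le l\le s).
\]
\end{thm}

These two statements give the main result, which contains Theorem~\ref{thm:intro}.

\begin{thm}[Main result]\label{thm:main}
Let $N\ge4$, $d\in\{2,3\}$, $r\in\{2,\dots,\infty,\omega\}$, $\mu_0\in(0,\mu_R)$ and $m_1,\dots,m_{N-2}>0$. Let $\mathcal U$ be a neighborhood of $(\mu_0,0)$, and let $\mathcal O_1,\dots,\mathcal O_s$ be nonempty open subsets of $\Emb^r(\B)$, where $\B\subset\R^{2d(N-2)}$. For every sufficiently small $\eps>0$ there is $(\mu,e)\in\mathcal U$, with $e>0$, such that $\cP$ has a primitive renormalization in each $\mathcal O_l$. The same then holds for all nearby masses, energies and angular momenta.
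\end{thm}

\begin{proof}
Take $(\mu_*,e_*)$ in the interior of $\mathcal U$. By Lemma~\ref{lem:elem}, each $\mathcal O_l$ contains an elementary map $F_l$. Apply Theorem~\ref{thm:gen}, and then Theorem~\ref{thm:ren} on $\bigcup_l(Y_l+\cK)$. The charts $\phi(Y_l+\cdot)$ give primitive renormalizations that are $2\eta$-close to $F_l$ on $\cK$. They lie in $\mathcal O_l$ when $\eta$ is small. Finally, $\cP^T$ and the Darboux charts depend continuously on the parameters, and disjointness of finitely many compact sets is an open condition.
\end{proof}

\section{The Lagrange point and the collision set}\label{sec:L4}

\subsection{Proof of Proposition~\ref{prop:L4}}

\emph{The circular case.} Use rotating and pulsating coordinates, with the true anomaly $f$ as time. In suitable axes, the planar variational equation at $L_4$ is (see \cite{Da})
\[
x''-2y'=\frac{\lambda_1x}{1+e\cos f},\qquad y''+2x'=\frac{\lambda_2y}{1+e\cos f},\qquad \lambda_{1,2}=\tfrac32\Big(1\pm\sqrt{1-3\mu(1-\mu)}\Big).
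\]
Its Hamiltonian is the one for $e=0$ plus $\frac{e\cos f}{1+e\cos f}V$, where $V=\frac12(\lambda_1x^2+\lambda_2y^2)$. For $e=0$ and $0<\mu<\mu_R$, a linear symplectic change reduces the Hamiltonian to $\omega_1I_1+\omega_2I_2$, with
\[
\omega_1^2+\omega_2^2=1,\qquad4\omega_1^2\omega_2^2=27\mu(1-\mu),\qquad0<-\omega_2<\omega_1 .
\]
The mode of frequency $\omega_\alpha$ is $(x,y)=(1,i\rho_\alpha)e^{i\omega_\alpha f}$, where $\rho_\alpha^2=(\omega_\alpha^2+\lambda_1)/(\omega_\alpha^2+\lambda_2)$. So the two modes trace nondegenerate ellipses that are not homothetic. The plane $\{x=y=0\}$ is therefore the graph of a real linear map $Bu=B'u+B''\bar u$ that is not a similarity. This plane is Lagrangian, so
\[
\det B=|B'|^2-|B''|^2=-1 .
\]
In particular $B'$ and $B''$ are both nonzero. The coefficient of $\zeta_2^2$ in $V$ is also nonzero, being proportional to
\[
\lambda_1-\lambda_2\rho_2^2=\frac{\omega_2^2(\lambda_1-\lambda_2)}{\omega_2^2+\lambda_2}.
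\]

\emph{Small eccentricity.} Let $\mu_a$ be the value at which $2\omega_2+1=0$. For $\mu\neq\mu_a$ the planar multipliers are simple, so there are Floquet coordinates analytic in $(\mu,e)$ near $(\mu,0)$. To first order in $e$, they are generated by a quadratic Hamiltonian whose coefficients are those of $V\cos f$ divided by $i(\pm\omega_\alpha\pm\omega_\beta\pm1)$. The only divisors that vanish in $(0,\mu_R)$ are $\pm(2\omega_2+1)$. They belong to $\zeta_2^2e^{if}$ and its conjugate. This has two consequences.

First, $\omega_\alpha(\mu,e)=\omega_\alpha+e^2\omega_\alpha^{(2)}+O(e^3)$. Since $\{\zeta_2^2,\bar\zeta_2^2\}$ is a nonzero multiple of $I_2$, the function $\omega_2^{(2)}$ has a pole at $\mu_a$, while $\omega_1^{(2)}$ is regular there. The Jacobian of the frequency map is
\[
2e\big(\omega_2^{(2)}\partial_\mu\omega_1-\omega_1^{(2)}\partial_\mu\omega_2\big)+O(e^2).
\]
As $\partial_\mu\omega_1\ne0$, its leading coefficient has a pole and is not identically zero.

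Second, in Floquet coordinates
\[
|B'(f)|^2=|B'|^2+e\re\big(\chi(\mu)e^{if}\big)+O(e^2).
\]
The singular part of the first order change is $\zeta_2\mapsto\zeta_2+e\,C_1e^{-if}\bar\zeta_2/(2\omega_2+1)$, with $C_1\neq0$. It changes $B'$ by a nonzero multiple of $e\,e^{-if}\overline{B''}/(2\omega_2+1)$. Since $B'B''\ne0$, the function $\chi$ also has a pole at $\mu_a$.

Thus, for $\mu$ outside a discrete set and small $e>0$, the frequency map is a local diffeomorphism and $|B'(f)|$ has a unique maximum, which is nondegenerate. The minimum of $|B(f)e^{i\theta}|$ over $\theta$ is $\sqrt{1+|B'(f)|^2}-|B'(f)|$. It is attained nondegenerately at two opposite points. Returning to the time $t$ only multiplies $\zeta_\alpha$ by the periodic factor $e^{i\omega_\alpha(t-f)}$. This proves (c).

\emph{Nonlinear terms.} The vertical variational equation is $\ddot q_3+q_3/|Q|^3=0$. The two components of $Q$ solve it, so its monodromy is the identity. We take its initial condition as the coordinate $\zeta_3$. Excluding finitely many more values of $\mu$, we have $k\cdot\omega\notin\Z$ for $0<|k_1|+|k_2|\le6$. Birkhoff normalization, carried out equivariantly under the reflection, then gives the stated form of $\cH$, analytically in $(\mu,e)$ down to $e=0$.

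For $e=0$ the quartic coefficients are classical. By \cite{DD} (see also \cite{MS}),
\begin{align*}
A_{11}&=\frac{\omega_2^2(81-696\omega_1^2+124\omega_1^4)}{72(1-2\omega_1^2)^2(1-5\omega_1^2)},\\
A_{12}&=\frac{\omega_1\omega_2(43+64\omega_1^2\omega_2^2)}{6(1-2\omega_1^2)(1-2\omega_2^2)(1-5\omega_1^2)(1-5\omega_2^2)},
\end{align*}
and $A_{22}$ is obtained from $A_{11}$ by exchanging the indices. By \cite{Ma},
\[
S_1=\frac{8\omega_1\omega_2^2}{3(2\omega_1^2-1)(4-\omega_1^2)}\,\frac{|\zeta_3|^2}2 .
\]
At $5\omega_2^2=1$ the function $A_{12}^2$ has a double pole, and $A_{11}A_{22}$ has at most a simple one. So $\det A\not\equiv0$, and (b) holds for $\mu$ outside a discrete set and small $e$.

All these conditions are open in $(\mu,e)$, and rational vectors with odd denominators are dense. We can therefore also satisfy (a).\qed

\subsection{Proof of Proposition~\ref{prop:coll}}\label{ss:coll}

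Two linear motions with relative amplitude $W\in\C^2\setminus\{0\}$ collide at time $t$ exactly when
\begin{equation}\label{eq:cone}
W=\varrho\,e^{-i\omega^*t}(e^{i\theta},B_te^{i\theta})\qquad\text{for some }\varrho>0,\ \theta\in\R .
\end{equation}
Their relative velocity $v=\partial_t(\Pi_te^{i\omega^*t})W$ is then nonzero, because the relative position is a nontrivial solution of a second order linear equation. Along the set \eqref{eq:cone} we have
\begin{equation}\label{eq:dcone}
\Pi_te^{i\omega^*t}dW+v\,dt=0 .
\end{equation}

The map $(t,\theta)\mapsto\xi=\arg W$ is a local diffeomorphism at $(t_*,\theta_*)$. Indeed, for fixed $\varrho$ both $|W_1|$ and $|W_2|$ are stationary there. So $d\xi=0$ gives $dW=0$, then $dt=0$ by \eqref{eq:dcone}, and then $d\theta=0$. Define
\[
G(\xi)=\log|B_te^{i\theta}|.
\]
This function has a nondegenerate minimum $\log s_*$ at a point $\xi_*$. The part of \eqref{eq:cone} with $(t,\theta)$ near $(t_*,\theta_*)$ is the hypersurface $\log|W_2/W_1|=G(\arg W)$.

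Let $\mathbf n$ be a unit normal to $v$ in the plane. By \eqref{eq:dcone}, the nonzero linear form $\langle\mathbf n,\Pi_te^{i\omega^*t}\,\cdot\,\rangle$ annihilates the tangent space of this hypersurface. Hence, for some $C_2\neq0$ and all $\delta W\in\C^2$,
\begin{equation}\label{eq:conormal}
\langle\mathbf n,\Pi_te^{i\omega^*t}\delta W\rangle=C_2\big(\re(w_2-w_1)-\nabla G(\xi)\cdot\im w\big),\qquad w=\delta W/W .
\end{equation}

Take $a_j$ close to $(j,s_*/2)$. For nonconsecutive bodies $|W_2/W_1|<s_*$, so they never collide. For the pair $j,j+1$ we have $W=a_je^{ix_j}-a_{j+1}e^{ix_{j+1}}$. With $\psi=x_{j+1}-x_j$,
\[
\Big|\frac{W_2}{W_1}\Big|=\rho_j(\psi):=\frac{|a_{j,2}-a_{j+1,2}e^{i\psi_2}|}{|a_{j,1}-a_{j+1,1}e^{i\psi_1}|}.
\]
This function has a unique maximum modulo $2\pi$, at $\psi=(0,\pi)$. It is nondegenerate and its value is close to $s_*$. We require that this value exceed $s_*$.

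The pair $(\arg W,\psi)$ is a local coordinate system for $x=(x_j,x_{j+1})$. So
\[
g_j(x)=G(\arg W)-\log\rho_j(\psi)
\]
has a minimum, with small negative value, where $(\arg W,\psi)=(\xi_*,(0,\pi))$. Its Hessian is positive definite on a ball about this point, uniformly in the amplitudes. Hence $K_j=\{g_j\le0\}$ is a small convex body with analytic boundary of positive curvature, and (c) holds.

At any collision, $s_*\le|B_te^{i\theta}|=\rho_j(\psi)\le\max\rho_j$. So $\psi$ is near $(0,\pi)$ modulo $2\pi$, and $(t,\theta)$ is near $(t_*+2\pi p,\theta_*+\pi p')$ for some integers $p,p'$. This means that $x\in\partial K_j+\gamma$, with
\[
\gamma\equiv-2\pi p\,(\omega^*,\omega^*)+p'(\pi,\pi,\pi,\pi)\pmod{2\pi\Z^4}.
\]
Since $\ell$ is odd, $\gamma$ determines $p$ modulo $\ell$ and $p'$ modulo $2$. This proves (b). Note that translation by $\gamma$ multiplies both $v$ and the planar part of $\Pi_\sigma$ by $(-1)^{p'}$. It therefore leaves $k_\sigma$ and $h_\sigma$ unchanged.

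We may assume $a_{j,2}\ne a_{j+1,2}$. The quadratic form in (a) is close to $(2j+1)S_1$, so it is nondegenerate. The conditions imposed so far hold on a nonempty open set of amplitudes. They are preserved, and $K_j$ is unchanged, when all amplitudes are multiplied by a common factor. Since $A$ is invertible, they hold on an open cone in the variables $(a_1^2,\kappa_1,\dots,\kappa_{n-1})$. Every large dilate of a disk contains primitive vectors with nonzero components, which gives (a).\qed

\section{Arbitrarily many prescribed encounters}\label{sec:tune}

\subsection{Crossing times}

For a large integer $L$, put $\nu_1=(L,L^2)$ and $\nu_{j+1}=\nu_j+\kappa_j$. Given $\varphi\in\R^{2n}$, let the phases drift according to
\[
x_j(\tau)=\varphi_j+\nu_j\tau .
\]
A \emph{crossing} is an intersection of a line $\tau\mapsto(x_j,x_{j+1})(\tau)$ with a translate $\partial K_j+\gamma$, $\gamma\in\Gamma$. We count crossings modulo the period $2\pi$ in $\tau$, so there are finitely many. A crossing with $\tau\in(0,2\pi)$ defines the encounter $(j,\tau,(x_j,x_{j+1})(\tau)-\gamma)$.

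\begin{lem}\label{lem:dense}
Let $\sigma_1,\dots,\sigma_M$ be admissible encounters with distinct times. There are $L$ and $\varphi^0$ such that all crossings are transverse and $M$ of them define encounters as close as desired to $\sigma_1,\dots,\sigma_M$. No two of these $M$ crossings are the ends of the same chord.
\end{lem}

\begin{proof}
Choose $\varphi$ so that $x_{j+1}(\tau)-x_j(\tau)=\psi_j(\tau)$ for all $j$. For given $j$ and $\tau$, the admissible encounters are parametrized by the strictly convex closed curve
\begin{equation}\label{eq:curve}
\mathcal C_{j,\tau}=\{\xi:G(\xi)=\log\rho_j(\psi_j(\tau))\}.
\end{equation}
After a small change of $\sigma_l$ we may assume $\partial_{\xi_2}G\neq0$ at the corresponding point $\xi_l$. Along the line, $\arg W$ equals $(L,L^2)\tau$ plus a smooth function independent of $L$. At some time within $O(1/L)$ of $\tau_l$, it therefore passes within $O(1/L)$ of $\xi_l$ modulo $2\pi$. It moves with speed about $L^2$ in a direction close to $(0,1)$, so it crosses the slowly moving curve \eqref{eq:curve} transversally nearby.

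Chords last $O(L^{-2})$, which gives the last assertion. By Sard's theorem, a small change of $\varphi$ makes all other crossings transverse.
\end{proof}

We call these $M$ crossings \emph{selected}. Every crossing time is an analytic function of $\varphi$ near $\varphi^0$.

\begin{lem}\label{lem:indep}
Let $\tau_1(\varphi),\dots,\tau_M(\varphi)$ be the selected crossing times, and let $\tau_0(\varphi)$ be the time of any other crossing. Then $1,\tau_0,\tau_1,\dots,\tau_M$ are linearly independent over $\R$.
\end{lem}

\begin{proof}
Let $D_{j,\gamma}\subset\R^{2n}$ be the set of $\varphi$ for which the line meets the interior of $K_j+\gamma$. It is a cylinder over a bounded convex domain of $\R^3$ with analytic boundary. Its axis is the subspace $\{(\varphi_j,\varphi_{j+1})\in\R(\nu_j,\nu_{j+1})\}$. The entry and exit times are analytic on $D_{j,\gamma}$. Their gradients tend to infinity at every boundary point, because the line becomes tangent there.

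Suppose that $D_{j,\gamma}\subset D_{j',\gamma'}$. Comparing axes gives $j=j'$. A bounded set is not contained in a nontrivial translate of itself, so $\gamma-\gamma'=s(\nu_j,\nu_{j+1})$ for some real $s$. The two halves of any vector of $\Gamma$ differ by an element of $2\pi\Z^2$. Thus $s\kappa_j\in2\pi\Z^2$, and $s\in2\pi\Z$ because $\kappa_j$ is primitive. We conclude that the domains of different chords are never contained in one another.

Now assume that $\sum_l\beta_l\tau_l$ is constant, with the $\beta_l$ not all zero. Let $D_l$ be the domain of $\tau_l$, and let $D$ be the intersection of the $D_l$ with $\beta_l\neq0$. The relation extends to the convex open set $D$. Distinct hypersurfaces $\partial D_l$ are connected and analytic, so they meet in sets of zero $(2n-1)$-dimensional measure. Hence a dense subset of $\partial D$ consists of points that lie on only one of them.

At such a point the infinite gradients must cancel. So both ends of the corresponding chord occur in the relation. One of them must be $\tau_0$; let $\tau_1$ be the other. It follows that $\partial D\subset\partial D_1$, and thus $D=D_1$. By the previous paragraph no other chord occurs, so $\beta_0\tau_0+\beta_1\tau_1$ is constant. Each crossing time has derivative $-1$ in the direction $(\nu_1,\dots,\nu_n)$, which gives $\beta_0=-\beta_1$. Then the chord has constant length. This is impossible, since its length tends to zero at $\partial D_1$.
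\end{proof}

\subsection{Reference motions}

Let $T\in\ell\Z$ be large and put $R=T^{-1/2}$. By Proposition~\ref{prop:L4}(a) we can define $(\mu,e)$ by
\[
\omega(\mu,e)=\omega^*+R^2\big(\nu_1-\tfrac12Aa_1^2\big).
\]
Since $A$ is invertible, the implicit function theorem gives analytic $a_j(R)=a_j+O(R^2)$ such that, for these parameters,
\[
\partial_I\cH\big(\tfrac12R^2a_j(R)^2,0\big)=\omega^*+R^2\nu_j .
\]
The truncated Hamiltonian $\cH$ then has the planar $2\pi T$-periodic solutions
\begin{equation}\label{eq:ref}
\zeta_j^{\rm ref}=R\,e^{i(\omega^*t+x_j(\tau))}a_j(R),\qquad\tau=t/T .
\end{equation}

For the moment regard $t\in\R/2\pi\ell\Z$ and $\tau\in\R/2\pi\Z$ as independent variables. Let $R\,\Delta_{jj'}(t,\tau;\varphi,R)\in\R^2$ be the difference of the positions of $\Psi_t(\zeta_j^{\rm ref})$ and $\Psi_t(\zeta_{j'}^{\rm ref})$. The function $\Delta_{jj'}$ is analytic up to $R=0$, where its zeros are the crossings. At such a zero $\partial_t\Delta=v$. By \eqref{eq:conormal}, the normal component of $\partial_\tau\Delta$ is a nonzero multiple of $dg_j(\nu_j,\nu_{j+1})$. So transverse crossings are nondegenerate zeros.

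For $(\varphi,R)$ near $(\varphi^0,0)$, the zeros are therefore analytic functions $(t_l,\tau_l)(\varphi,R)$, $1\le l\le M'$. We number them so that the first $M$ are the selected ones. Put
\[
y_l(\varphi)=\frac{T\tau_l(\varphi,R)-t_l(\varphi,R)}{2\pi\ell}.
\]
On the actual trajectory $\tau=t/T$ we have, for $p\in\Z$,
\begin{equation}\label{eq:pass}
t=t_l+2\pi\ell p+s\quad\Longrightarrow\quad\tau-\tau_l=\frac{s+2\pi\ell(p-y_l)}T .
\end{equation}
Thus $p-y_l$ measures by how much the $p$th passage misses the collision.

\subsection{Choice of the phases}

We write $\|y\|$ for the distance from $y$ to $\Z$.

\begin{lem}\label{lem:tune}
Let $c_1',\dots,c_M'\in\R$ and $1\le\lambda\log^2T\le2$. For large $T$ there is $\varphi$, tending to $\varphi^0$ as $T\to\infty$, such that
\[
\|y_l(\varphi)-\lambda c_l'\|<\lambda^2\quad(l\le M),\qquad\|y_l(\varphi)\|>\frac1{8M'}\quad(l>M).
\]
\end{lem}

\begin{proof}
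We use van der Corput's estimate \cite[Chapter VIII, Proposition 5]{St}. It states that if some derivative of $F$ of order $k\ge1$ is bounded away from zero on the support of a test function $\chi$, then $\int\chi\,e^{i\Lambda F}=O(\Lambda^{-1/k})$, uniformly for $F$ bounded in $C^{k+1}$.

Let $\chi\ge0$ be a test function of integral one supported in a small ball about $\varphi^0$. Fix $l>M$ and put $y=(y_1,\dots,y_M,y_l)$. As $T\to\infty$, $y/T$ converges with all derivatives to $(\tau_1,\dots,\tau_M,\tau_l)/2\pi\ell$. By Lemma~\ref{lem:indep}, the scalar product of this limit with any unit vector is a nonconstant analytic function. At each point it therefore has a nonzero derivative of some positive order. Compactness of the unit sphere and a partition of unity give $\delta>0$ such that
\[
\int\chi\,e^{2\pi i\,k\cdot y}\,d\varphi=O(T^{-\delta})\qquad\text{uniformly in }k\in\Z^{M+1}\setminus\{0\}.
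\]

The tent function $f_w(y)=\max(0,1-\|y\|/w)$, $w<1/2$, has mean $w$. Its Fourier coefficients are nonnegative and have sum one. Expanding in Fourier series, we obtain
\[
\int\chi\prod_{l\le M}f_{\lambda^2}(y_l-\lambda c_l')\Big(1-2\sum_{l>M}f_{1/(4M')}(y_l)\Big)\,d\varphi\ \ge\ \tfrac12\lambda^{2M}-O(T^{-\delta})>0 .
\]
Any point where the integrand is positive satisfies the required inequalities. The ball about $\varphi^0$ was arbitrarily small.
\end{proof}

\section{Renormalization along a sequence of weak encounters}\label{sec:ren}

We prove Theorem~\ref{thm:ren}. Kicks depend continuously on the encounter. By Lemma~\ref{lem:dense}, we may therefore replace the encounters of $\cW$ by those of the selected crossings, and prove convergence to the resulting composition.

\subsection{Scaling}

For small $\eps$, choose $T\in\ell\Z$ so that $\lambda:=\eps^{1/2}T^{7/4}$ satisfies $1\le\lambda\log^2T\le2$. Put $b=\lambda R^3$. Then
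\begin{equation}\label{eq:scales}
\eps=Rb^2,\qquad\frac{\eps}{bR^2}=\frac bR=\frac\lambda T .
\end{equation}
At the $l$th selected crossing define $c_l'$ by
\[
c_l=-2\pi\ell\,c_l'\,\langle\mathbf n,\partial_\tau\Delta\rangle ,
\]
where $\mathbf n$ is the positive unit normal to $v$. This is possible by transversality. Take $\varphi$ from Lemma~\ref{lem:tune}, and introduce $Z\in E$ by
\begin{equation}\label{eq:Z}
(q_j,p_j)=\Psi_t\big(\zeta_j^{\rm ref}(t)+b\,e^{i(\omega^*t+x_j(t/T))}Z_j\big).
\end{equation}
This change is conformally symplectic for $\Omega$ and $2\pi T$-periodic.

Let $Z$ range in a fixed complex ball. Linearizing the vector field of $\cH$ along \eqref{eq:ref} gives $R^2\cN Z+O(R^4+Rb)$. The remainder of the normal form contributes $O(R^6/b)$, and the last term of \eqref{eq:red} contributes $O(\eps/b)$. All these errors are $o(1/T)$, because $TR^6/b=R/\lambda\to0$. Hence
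\begin{equation}\label{eq:Zdot}
\frac{dZ}{dt}=\frac1T\big(\cN Z+o(1)\big)+\mathcal F(Z,t),
\end{equation}
where $\mathcal F$ is the mutual attraction of the small bodies.

The relative positions are $R\Delta_{jj'}+O(b)$. Whenever $R|\Delta_{jj'}|$ exceeds a large multiple of $b$, the corresponding distance extends holomorphically to the ball. By \eqref{eq:scales}, that pair then contributes to $\mathcal F$ at most
\begin{equation}\label{eq:F}
O\Big(\frac{\lambda}{T|\Delta_{jj'}|^2}\Big).
\end{equation}

\subsection{Passages that are not selected}

The zeros of $\Delta_{jj'}$ are nondegenerate. So $|\Delta_{jj'}|$ is bounded below away from them and, by \eqref{eq:pass}, it is at least a constant times $|s|+|p-y_l|/T$ near them. The part of $[0,2\pi T]$ spent away from the zeros contributes $O(\lambda)$ to the integral of \eqref{eq:F}. The $p$th passage by the $l$th zero contributes a constant times
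\[
\frac\lambda T\int_\R\frac{ds}{(|s|+|p-y_l|/T)^2}=\frac{2\lambda}{|p-y_l|}.
\]

For each $l\le M$ there is one passage with $|p-y_l|=O(\lambda)$, which we call selected. By Lemma~\ref{lem:tune}, every other passage has $|p-y_l|>1/(8M')$. There are $O(T)$ of them, so their total contribution is $O(\lambda\log T)=o(1)$.

Fix a large constant $S$. The \emph{core} of a selected passage is the interval $|s|\le S\lambda/T$. The rest of that passage contributes $O(1/S)$. Altogether, outside the $M$ cores,
\begin{equation}\label{eq:L1}
\int\sup_Z|\mathcal F|\,dt=O(1/S)+o(1).
\end{equation}
Inside a core, the contribution of the other pairs is also $o(1)$.

\subsection{Selected passages}

Consider the core with encounter $\sigma=\sigma_l$, and put $s=\lambda u/T$. As noted in Section~\ref{ss:coll}, we may compute as if $\gamma=0$. By \eqref{eq:pass}, \eqref{eq:scales} and Lemma~\ref{lem:tune},
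\[
\frac{q_j-q_{j+1}}b\longrightarrow uv_\sigma+Y+\Pi_\sigma Z,\qquad Y=-2\pi\ell\,c_l'\,\partial_\tau\Delta ,
\]
uniformly for $|u|\le S$. The vector $Y$ is planar and its normal component is $c_l$. So the real vector $uv_\sigma+Y$ has length at least $|c_l|$, and the distance extends holomorphically to $|\Pi_\sigma Z|<|c_l|/4$. In particular $\eps U=O(\eps/b)\to0$, as Lemma~\ref{lem:red} requires.

Since $\eps=Rb^2$, equation \eqref{eq:Zdot}, written in the time $u$, converges to the system with Hamiltonian
\[
-\frac{m_jm_{j+1}}{|uv_\sigma+Y+\Pi_\sigma Z|}.
\]
The components of $\Pi_\sigma Z$ Poisson commute, so they are constant along this system. Let $y^\perp$ denote the part of $y$ orthogonal to $v$. The identity
\[
\int_\R\frac{y+uv}{|y+uv|^3}\,du=\frac{2y^\perp}{|v|\,|y^\perp|^2}=\frac1{|v|}\nabla_y\log|y^\perp|^2
\]
shows that the limiting map across the core is $e^{\tau_l\cN}\Phi_{\sigma_l,c_l}e^{-\tau_l\cN}+O(1/S)$.

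\subsection{End of the proof}

Choose the complex ball so large that it contains, with a margin, all limiting trajectories that start near $\cK$. Between the cores, \eqref{eq:Zdot}, \eqref{eq:L1} and Gronwall's inequality show that $Z$ follows the flow of $\cN$ in the time $\tau$, up to $O(1/S)+o(1)$. Induction over the $M$ cores shows that the solutions remain in the ball and in the domains of the kicks. Letting $\eps\to0$ and then $S\to\infty$, we find that the map $Z(0)\mapsto Z(2\pi T)$ converges to $e^{2\pi\cN}\circ\cW$, uniformly near $\cK$.

By Lemma~\ref{lem:red} and Moser's proof of the Darboux theorem, an analytic map $\id+O(\eps)$ on a fixed complex ball pulls the reduced form back to $\eps\Omega$. Let $\phi$ be the composition of \eqref{eq:Z} at $t=0$ with this map. It is conformally symplectic. Since $\eps=o(b)$, the correction does not affect the limit.

It remains to check disjointness. The set $\cP^p(\phi(\cK))$ lies within $O(b)$ of the reference point at $t=2\pi p$. At that point
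\[
\arg(\zeta_2^{\rm ref}/\zeta_1^{\rm ref})=\varphi_2-\varphi_1+2\pi p\,\kappa_1/T ,
\]
where the subscripts label the first two small bodies. Since $\kappa_1$ is primitive, these vectors are $2\pi/T$-separated modulo $2\pi$ for $0\le p<T$. So the reference points are at mutual distances at least a constant times $R/T=b/\lambda$, which is much larger than $b$.\qed

\section{The kicks generate all symplectic maps}\label{sec:gen}

We prove Theorem~\ref{thm:gen}. Write $E=E_0\oplus E_1$ for the splitting into planar and vertical variables. Call a polynomial \emph{even} if it is even in the vertical variables. When $d=2$ every polynomial is even.

\subsection{Attainable maps}

Let $\tau\in\cI$, and let $F$ be a holomorphic map on an open subset of the complexification of $E$. We say that $F$ is \emph{attainable at $\tau$} if the following holds for every compact subset $\cK$ of its domain and every $\eta>0$: there is a neighborhood of $\tau$, each open subinterval of which contains all the times of some word that is $\eta$-close to $F$ on $\cK$.

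Admissible kicks with time $\tau$ are attainable at $\tau$, by continuity. Attainable maps are closed under locally uniform limits. They are also closed under composition, as one sees by cutting the subinterval in two.

Let $\fg_\tau^+$ be the set of real polynomials whose flows, on their natural domains, are attainable at $\tau$ for all positive times. Put $\fg_\tau=\fg_\tau^+\cap(-\fg_\tau^+)$. The convergence of Euler's method gives the following criterion.
\begin{quote}
$(*)$ If there are maps attainable at $\tau$ of the form $\id+sX_F+o(s)$, locally uniformly as $s\downarrow0$, then $F\in\fg_\tau^+$.
\end{quote}
Apply $(*)$ to products and commutators of flows, as in \cite{BT1}. It follows that $\fg_\tau^+$ is a convex cone and that $\fg_\tau$ is a Lie algebra. Both are closed under limits of bounded degree.

We need two ways of enlarging a space of quadratic Hamiltonians. A space $V$ of linear forms is \emph{isotropic} if $\{V,V\}=0$.

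\begin{lem}\label{lem:alg}
Let $V$ be a space of linear forms with $\Sym^2V\subset\fg_\tau$. Let $v\in V$ satisfy $\{v,V\}\neq0$, and let $w$ be a linear form with $vw\in\fg_\tau$. Then $\Sym^2(V+\R w)\subset\fg_\tau$.
\end{lem}

\begin{proof}
Choose $u\in V$ with $\{u,v\}=1$. For $x\in V$ we have $\{ux,vw\}\equiv(x+\{x,v\}u)w$ modulo $\Sym^2V$. Taking first $x=u$ and then arbitrary $x$ gives $Vw\subset\fg_\tau$. Finally, $\{uw,vw\}\equiv w^2$ modulo $Vw$.
\end{proof}

\begin{lem}\label{lem:der}
Let $V_\tau$ be spanned by finitely many linear forms that depend analytically on $\tau\in\cI$. Suppose that, for every $\tau$, $V_\tau$ is not isotropic and $\Sym^2V_\tau\subset\fg_\tau$. Then $\Sym^2\big(\sum_{\tau'\in\cI}V_{\tau'}\big)\subset\fg_\tau$ for every $\tau$.
\end{lem}

\begin{proof}
Let $v(\tau)$ be an analytic family of linear forms with $v(\tau)^2\in\fg_\tau$ for all $\tau$. We claim that $v\dot v\in\fg_\tau$. The time-$\Lambda$ map of $v^2/2$ is $Z\mapsto Z+\Lambda v(Z)X_v$. Write $v(\tau+\delta)=v+\delta w$ and $\beta=w(X_v)$. For small $s$, apply the flow of $v(\tau)^2/2$ for time $s/\delta$, and then that of $v(\tau+\delta)^2/2$ for time $-s/(\delta(1+s\beta))$. The result is
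\[
Z\longmapsto Z-s\,v(Z)X_w-\frac{s}{1+s\beta}\,w(Z)(X_v+\delta X_w).
\]
For $\delta>0$ the two factors are in chronological order. So the limit as $\delta\downarrow0$ is approximated by words with times arbitrarily close to $\tau$. This holds for every $\tau$, and the limit is continuous in $\tau$. It is therefore attainable at $\tau$. It equals $\id-sX_{v\dot v}+O(s^2)$, with $s$ of either sign, and $(*)$ proves the claim.

The forms $v$ with $\{v,V_\tau\}\neq0$ at a given $\tau$ span the constant combinations of the given analytic family. By the claim and Lemma~\ref{lem:alg}, the hypotheses remain true after adjoining the derivatives of the spanning forms. We repeat this step. By analyticity, the derivatives of all orders at one point span $\sum_{\tau'}V_{\tau'}$.
\end{proof}

\subsection{The Hamiltonians available at one time}

Fix $j$ and $\tau\in\cI$. The admissible encounters are parametrized by the connected analytic curve $\mathcal C=\mathcal C_{j,\tau}$. Write $Z(\tau)=e^{\tau\cN}Z$ and, for $\alpha=1,2$, put
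\begin{equation}\label{eq:w}
w_\alpha=\frac{f_\alpha-u_\alpha f_\alpha'}{1-u_\alpha},\qquad f_\alpha=\frac{Z_{j,\alpha}(\tau)}{a_{j,\alpha}},\quad f'_\alpha=\frac{Z_{j+1,\alpha}(\tau)}{a_{j+1,\alpha}},\quad u=\frac{a_{j+1}}{a_j}e^{i\psi_j(\tau)} .
\end{equation}
This is the quantity $\delta W/W$ of \eqref{eq:conormal}, and it does not depend on $\xi\in\mathcal C$. So $k_\sigma$ is a nonzero multiple of $\re(w_2-w_1)-\nabla G(\xi)\cdot\im w$. As $\xi$ goes around $\mathcal C$, the gradient $\nabla G$ winds around the origin, so it does not stay on a line. Hence the $k_\sigma$ span
\[
V_\tau^0=\operatorname{span}\{\re(w_2-w_1),\ \im w_1,\ \im w_2\}.
\]
This is a three-dimensional subspace of a four-dimensional symplectic space, so it is not isotropic.

The form $h_\sigma$ is the value at time $t_j(x)$ of the vertical linear solution with coordinate $Z_{j,3}(\tau)-Z_{j+1,3}(\tau)$. The time $t_j(x)$ is not constant on $\mathcal C$, and the values at two distinct nearby times are independent forms. So the $h_\sigma$ span the space $V_\tau^1$ generated by the real and imaginary parts of $Z_{j,3}(\tau)-Z_{j+1,3}(\tau)$. It is not isotropic either.

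\begin{lem}\label{lem:one}
For every $\sigma\in\mathcal C$, the polynomials $k_\sigma$ and $k_\sigma^3-3k_\sigma h_\sigma^2$ belong to $\fg_\tau$. Moreover, $\Sym^2V_\tau^0$ and $\Sym^2V_\tau^1$ are contained in $\fg_\tau$.
\end{lem}

\begin{proof}
Put $F_\sigma=k_\sigma^2-h_\sigma^2$. Up to a positive factor and an additive constant, the Hamiltonian \eqref{eq:kick} is
\[
\frac{k_\sigma}c-\frac{F_\sigma}{2c^2}+\frac{k_\sigma^3-3k_\sigma h_\sigma^2}{3c^3}+O(c^{-4}),
\]
and all its terms commute. Letting $c\to\pm\infty$ in $(*)$ gives $k_\sigma\in\fg_\tau$. We can then cancel the linear term, which gives $-F_\sigma\in\fg_\tau^+$.

By analyticity, for a dense set of pairs $(\sigma,\tilde\sigma)$ we have $\{k_\sigma,k_{\tilde\sigma}\}\ne0$ and, if $d=3$, $\{h_\sigma,h_{\tilde\sigma}\}\neq0$. For such a pair the linear flow of $-F_\sigma-F_{\tilde\sigma}$ has compact closure. Its negative times are therefore limits of positive ones, and $F_\sigma+F_{\tilde\sigma}\in\fg_\tau^+$. Adding $-F_{\tilde\sigma}$ and passing to limits, we obtain $F_\sigma\in\fg_\tau$ for all $\sigma$. We can now cancel the quadratic term as well, and $c\to\pm\infty$ gives the cubic polynomial.

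If $d=3$ we must separate $k_\sigma^2$ from $h_\sigma^2$. Rotate the coordinates $\zeta_1$ and $\zeta_2$ so that $\theta_*=0$ and $B_{t_*}(x+iy)=s_*x-iy/s_*$. The curve $\mathcal C$ contains two encounters $\sigma,\tilde\sigma$ with $t=t_*$ and $\theta=\mp\beta$. Here $\beta>0$ is as small as we wish if the $K_j$ were chosen small enough. They have $h_\sigma=h_{\tilde\sigma}$.

The relative phases of these two encounters agree. Their relative displacements $\delta\zeta=e^{i\omega^*t_*}\delta W$, as functions of $Z$, therefore differ by the rotation $\mathcal R$ with angles
\[
\big(2\beta,\ 2\arg B_{t_*}e^{i\beta}\big)=2\beta\,(1,-s_*^{-2})+O(\beta^3).
\]
Up to nonzero factors, $k_\sigma=\Xi(\delta\zeta)$ and $k_{\tilde\sigma}=\tilde\Xi(\mathcal R\,\delta\zeta)$. The forms $\Xi$ and $\tilde\Xi$ are components of $\Pi_{t_*}$, so they commute. By \eqref{eq:conormal}, both equal $\re\delta\zeta_2-s_*\re\delta\zeta_1+O(\beta)$. Consequently $\{k_\sigma,k_{\tilde\sigma}\}$ is a nonzero multiple of
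\[
\{\Xi,\tilde\Xi\circ(\mathcal R-\id)\}=\pm2\beta\,(s_*^2-s_*^{-2})+O(\beta^2)\neq0 .
\]
Now $\{F_\sigma,\{F_\sigma,F_{\tilde\sigma}\}\}=8\{k_\sigma,k_{\tilde\sigma}\}^2k_\sigma^2$, so $k_\sigma^2\in\fg_\tau$. For any $\sigma'\in\mathcal C$ we have $\{F_{\sigma'},\{F_{\sigma'},k_\sigma^2\}\}=8\{k_{\sigma'},k_\sigma\}^2k_{\sigma'}^2$, and the coefficient is nonzero for a dense set of $\sigma'$. Hence all the $k_{\sigma'}^2$, and then all the $h_{\sigma'}^2$, belong to $\fg_\tau$.

Finally, $\{k^2,\tilde k^2\}=4\{k,\tilde k\}k\tilde k$ for linear forms $k,\tilde k$. Start from two noncommuting forms $k_\sigma,k_{\tilde\sigma}$ and adjoin, by Lemma~\ref{lem:alg}, the $k_{\sigma'}$ that do not commute with $k_\sigma$. This gives $\Sym^2V_\tau^0\subset\fg_\tau$. The same argument applies to $V_\tau^1$.
\end{proof}

\subsection{The role of the twist}

A single encounter sees only relative positions. The next lemma shows that the drift $\cN$ makes all the other variables accessible.

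\begin{lem}\label{lem:obs}
The sum over $\tau\in\cI$ of the spaces $V_\tau^0$ consists of all planar linear forms in $(Z_j,Z_{j+1})$. The sum of the spaces $V_\tau^1$ consists of all vertical ones.
\end{lem}

\begin{proof}
Suppose that a real vector $Z$ is annihilated by every $V_\tau^0$. By \eqref{eq:N}, the functions $f_\alpha,f_\alpha'$ in \eqref{eq:w} are affine in $\tau$. Dropping the index $\alpha$, the equation $\im w=0$ reads
\[
\im\big(f+|u|^2f'-uf'-\bar uf\big)=0 .
\]
Here $u$ has constant modulus and rotates with the nonzero frequency $\kappa_{j,\alpha}$. Separating frequencies gives $f'=\bar f$, and then $(1-|u|^2)\im f=0$. Since $|u|\neq1$, both $f$ and $f'$ are real for all $\tau$. By \eqref{eq:N} and $\det A\neq0$, the planar parts of $Z_j$ and $Z_{j+1}$ vanish.

If $Z$ is annihilated by every $V_\tau^1$, then $Z_{j,3}(\tau)=Z_{j+1,3}(\tau)$ for all $\tau$. Differentiating, this common value is a critical point of $\sum_\alpha(a_{j+1,\alpha}^2-a_{j,\alpha}^2)S_\alpha$. It vanishes by Proposition~\ref{prop:coll}(a).
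\end{proof}

\begin{prop}\label{prop:all}
For every $\tau\in\cI$, the algebra $\fg_\tau$ contains all even polynomials.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:der}, \ref{lem:one} and~\ref{lem:obs}, it contains the planar and the vertical quadratic forms of each pair of consecutive bodies. Consecutive pairs share a body, so Lemma~\ref{lem:alg} gives $\Sym^2E_0^*\oplus\Sym^2E_1^*\subset\fg_\tau$.

Thus $\fg_\tau$ is a module over $\mathfrak{sp}(E_0)\oplus\mathfrak{sp}(E_1)$. The modules $\Sym^aE_0^*\otimes\Sym^{a'}E_1^*$ are irreducible and pairwise nonisomorphic. By Lemma~\ref{lem:one}, $\fg_\tau$ contains those with $(a,a')=(1,0)$, $(3,0)$ and $(1,2)$. Let $x,p$ be conjugate planar coordinates and $y$ a vertical coordinate. The relations
\[
\{x^2p,x^a\}=\pm a\,x^{a+1},\qquad\{py^2,x^ay^{a'}\}=\pm a\,x^{a-1}y^{a'+2}
\]
produce a nonzero element of every module with $a'$ even.
\end{proof}

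\subsection{Proof of Theorem~\ref{thm:gen}}

Let $\mathcal B$ be a closed complex ball whose interior contains all the trajectories from $\cK$ of the flows that make up $F_1,\dots,F_s$. Let $y$ be a linear coordinate, vertical if $d=3$. Choose real vectors $Y_l$ so that the $2s$ closed disks $\pm y(Y_l+\mathcal B)\subset\C$ are pairwise disjoint.

Let $F$ be a real polynomial and fix $l$. By Runge's theorem there are real polynomials $\chi$ that converge to $1$ on the disk $y(Y_l+\mathcal B)$ and to $0$ on the other disks. Consider $\chi(y)F(\cdot-Y_l)$ and, if $d=3$, add its vertical reflection. We obtain even polynomials that converge to $F(\cdot-Y_l)$ on $Y_l+\mathcal B$, and to zero on $Y_{l'}+\mathcal B$ for $l'\neq l$.

By Proposition~\ref{prop:all} their flows are attainable. Composing them, we see that the map given by $Y_l+Z\mapsto Y_l+F_l(Z)$ near each $Y_l+\cK$ is attainable. So is its composition with $e^{-2\pi\cN}$, because the Hamiltonian of $\cN$ is even. Any word close enough to this composition has the required property.\qed

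\appendix
\section{Polynomial approximation}\label{app}

\begin{lem}\label{lem:elem}
Elementary maps are dense in $\Emb^r(\B)$ for $r\in\{2,\dots,\infty,\omega\}$.
\end{lem}

\begin{proof}
Let $r\le\infty$. Replacing $F(Z)$ by $F(sZ)/s$, with $s<1$ close to $1$, we may assume that $F$ is defined on a larger ball. Turaev's theorem \cite[Theorem~1]{Tu} states that a $C^r$ symplectic embedding of a ball of any dimension is a $C^r$ limit, on compact subsets, of compositions of maps
\[
(x,y)\mapsto(y+y_0,\,-x+\nabla V(y)),
\]
with $y_0$ constant and $V$ a polynomial. Each of these is the product of a shear, a rotation and a translation, so it is elementary.

For $r=\omega$ we use a standard argument; compare \cite{BT1}. Affine symplectic maps are elementary, so we may assume $F(0)=0$ and $DF(0)=\id$. Then $F_s(Z)=F(sZ)/s$, $0\le s\le1$, is an analytic isotopy from the identity to $F$. It is generated by a Hamiltonian that is analytic near the contractible compact set $\{(s,F_s(Z)):0\le s\le1,\ Z\in\B\}$. This set is real, hence polynomially convex. By the Oka--Weil theorem, the Hamiltonian is a uniform limit of real polynomials in $(s,Z)$ on a fixed complex neighborhood of it. Freezing $s$ on the intervals of a fine partition gives elementary maps that converge to $F$ on a fixed complex neighborhood of $\B$.
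\end{proof}

\end{document}
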